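\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbf L}
\newcommand{\sk}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dom}{Dom}

\newtheorem{thm}{Theorem}
\newtheorem*{thms}{Main result (informal)}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A dimension-free Mikhlin theorem]{A dimension-free Mikhlin theorem for Fourier multipliers and orthogonal expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Mikhlin multiplier theorem whose constants do not depend on the dimension. The symbols may be matrix-valued and need no symmetry. They are only assumed bounded and holomorphic in a cone $|\Im\zeta|<\theta|\Re\zeta|$. We determine the order of the critical aperture $\theta_p$ for $L^p(\R^d)$: it is comparable to $1/\log(1/|p-2|)$ as $p\to2$, and $1-\theta_p$ is comparable to $1/\max(p,p/(p-1))$. The multiplier theorem also holds for multi-dimensional Hermite, Laguerre and Jacobi expansions, where it contains the dimension-free boundedness of Riesz transforms of every order and of a large class of joint spectral multipliers.
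\end{abstract}

\maketitle

\section{Introduction}

The Mikhlin--H\"ormander theorem says that a Fourier multiplier $m(-i\nabla)$ is bounded on $L^p(\R^d)$, $1<p<\infty$, if $|\xi|^k|\nabla^km(\xi)|$ is bounded for $k\le\lfloor d/2\rfloor+1$. Both the number of derivatives and the resulting bound grow with $d$. For the particular symbol $\xi/|\xi|$, Stein \cite{St1} showed that the bound can be taken independent of $d$. In the same note he asked for a formulation of Euclidean harmonic analysis that would display this uniformity. Stein's inequality has since been carried over to many settings. In particular, Wr\'obel \cite{Wr2} proved it for the Riesz transforms of a general class of orthogonal expansions on product spaces.

The aim of this paper is to pass from Riesz transforms to general multipliers. We ask which Mikhlin-type conditions give bounds independent of the dimension, and for which $p$. On $\R^d$ the answer is as follows.

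\begin{thms}
Let $B\ge1$. Suppose that a scalar or matrix-valued function $m$ on $\R^d\setminus\{0\}$ satisfies
\begin{equation}\label{eq:mik}
|\partial_{e_1}\cdots\partial_{e_k}m(\xi)|\le B^k\,k!\,|\xi|^{-k}
\end{equation}
for all $k\ge0$ and all unit vectors $e_1,\dots,e_k$. Then
$$\|m(-i\nabla)f\|_p\le C(p,B)\|f\|_p\qquad\text{if }\ |1-2/p|\le e^{-12B},$$
with a constant independent of $d$. If $|1-2/p|\ge100\,e^{-B/3600}$, there are real-valued symbols satisfying \eqref{eq:mik} whose $L^p$ norms grow exponentially with $d$.
\end{thms}

Thus analyticity is sufficient, no weaker smoothness class is, and the admissible range of $p$ is exponentially small in $B$. To reach every $p\in(1,\infty)$ we state the hypothesis in terms of the cones
$$V_\theta=\{\xi+i\eta\colon \xi,\eta\in\R^d,\ |\eta|<\theta|\xi|\},\qquad 0<\theta<1.$$
Let $\theta_p$ be the infimum of those $\theta$ for which all bounded holomorphic matrix-valued functions on $V_\theta$ are $L^p(\R^d)$ multipliers, with norm at most a dimension-free constant times their supremum. Put $\gamma=|1-2/p|$ and $p^*=\max(p,p/(p-1))$. Theorems \ref{thm:main} and \ref{thm:sharp} give, for $p\ne2$,
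\begin{equation}\label{eq:summary}
\frac1{600\log(100/\gamma)}\le\theta_p\le\frac6{\log(1/\gamma)}\qquad\text{and}\qquad \frac1{4p^*}\le1-\theta_p^2\le\frac2{p^*}.
\end{equation}
The first pair of inequalities gives the order of $\theta_p$ as $p\to2$. The second gives the order of $1-\theta_p$ as $p\to1$ or $p\to\infty$.

The positive result is proved for product orthogonal expansions of the type studied in \cite{NS2,Wr2}, with $\R^d$ as a special case. The role of $-i\nabla$ is played by the symmetrized derivatives of Nowak and Stempak \cite{NS}. The theorem applies to all seven families of expansions treated in \cite[Section 5]{Wr2}. There the Riesz vector corresponds to the single symbol $\xi/|\xi|$, and other symbols give higher order Riesz transforms and joint spectral multipliers $M(L_1,\dots,L_d)$. See Section \ref{sec:ex}.

Let us describe the closest earlier work. For \emph{radial} symbols, dimension-free bounds follow from the universal multiplier theorems of Cowling \cite{Co} and of Carbonaro and Dragi\v cevi\'c \cite{CD}. In that case an aperture of order $\gamma$ suffices, so \eqref{eq:summary} shows that general symbols behave very differently. Duoandikoetxea and Rubio de Francia \cite{DR} treated higher order Riesz transforms given by spherical harmonics of a fixed degree. Wr\'obel \cite{Wr1} used a joint holomorphic calculus of two operators to bound single Riesz transforms. Junge, Mei and Parcet \cite[Theorem B2]{JMP} proved a multiplier theorem with a dimension-free constant, in terms of a Sobolev norm of order greater than $d/2$. Recently Chen, Chewi, Lu and Zhang \cite{CCLZ} bounded the full tensor of Gaussian Riesz transforms of even order $k$ by $(Cp^*)^{k/2}$ for $p\le2$. We know of no earlier dimension-free theorem for general symbols under a condition such as \eqref{eq:mik}.

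The proof has two steps. First, we expand the symbol into homogeneous polynomials whose coefficients depend on $|\xi|^2$. For narrow cones this uses a classical summation method based on conformal mapping; compare \cite{Ba}. Second, we bound each term using only its $L^2$ norm and the locality of differential operators. That these two properties can give dimension-free estimates is the idea behind the weak type theorem of Ouyang, Spector and Stockdale \cite{OSS}. Their tool is an obstacle problem. We instead combine finite propagation speed, in the spirit of Sikora \cite{Si}, with Wang's Harnack inequality \cite{Wa1}, which takes the place of the doubling condition. The counterexamples near $p=2$ are built from error-correcting codes.

The numerical constants in \eqref{eq:summary} are not optimal, and we do not find $\theta_p$ exactly. The inequality $1-\theta_p^2\le2/p^*$ uses vector-valued symbols. We also do not recover the linear dependence on $p^*$ obtained for the Riesz vector in \cite{Wr2}.

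{\bf Notations.} We write $\N=\{0,1,\dots\}$ and, for $1<p<\infty$,
$$p^*=\max\Big(p,\frac p{p-1}\Big),\qquad \gamma=\Big|1-\frac2p\Big|=1-\frac2{p^*}.$$
The letters $H,H_1,H_2$ denote finite-dimensional complex Hilbert spaces. The symbol $|\cdot|$ is the Hilbert norm of a vector and the operator norm of a matrix. For $\zeta,\zeta'\in\C^n$ we set $\zeta\cdot\zeta'=\sum\zeta_j\zeta_j'$, without conjugation, and $\Sigma_\varphi=\{z\neq0\colon|\arg z|<\varphi\}$. Constants depend only on the parameters displayed. They never depend on $d$, on the spaces $H$, or on the expansion.

\section{Preliminaries}\label{sec:pre}

We use the framework of \cite{NS2,Wr2}, with each variable measured by arclength, so that first order coefficients equal $1$. For $i=1,\dots,d$ let $X_i\subseteq\R$ be an open interval and $d\mu_i=w_i\,dx_i$, with $w_i$ smooth and positive. Let $q_i$ be a smooth real function on $X_i$ and let $a_i\ge0$. We consider
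$$\delta_i=\partial_{x_i}+q_i$$
on $L^2(X_i,\mu_i)$ with its maximal domain. Its adjoint $\delta_i^*$ is the closure of the formal adjoint from $C_c^\infty(X_i)$. Put
$$L_i=\delta_i^*\delta_i+a_i,\qquad M_i=\delta_i\delta_i^*+a_i.$$
Let $\tilde L_i$ be the Neumann operator, defined by the form $\int|f'|^2d\mu_i$ on its maximal domain. As differential expressions, $L_i=\tilde L_i+r_i$ and $M_i=\tilde L_i+r_i+v_i$, where
\begin{equation}\label{eq:rv}
r_i=a_i+q_i^2-q_i'-q_i\,w_i'/w_i,\qquad v_i=2q_i'-(\log w_i)''.
\end{equation}
We make two assumptions, for each $i$:
\begin{gather}
\text{\it $w_i$ is log-concave;}\tag{H1}\label{H1}\\
|e^{-tL_i}f|\le e^{-t\tilde L_i}|f|\quad\text{\it and}\quad|e^{-tM_i}f|\le e^{-t\tilde L_i}|f|\quad\text{\it for all $t>0$ and $f$.}\tag{H2}\label{H2}
\end{gather}
When $q_i=0$, both follow from the commutator condition $v_i\ge0$ of \cite{Wr2}. We check this, and the remaining classical cases, in Section \ref{sec:ex}. The spectrum need not be discrete.

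Set $X=\prod X_i$, $\mu=\bigotimes\mu_i$ and $P_t=\bigotimes e^{-t\tilde L_i}$. With $E=\{0,1\}^d$ we write
$$\LL^p(H)=L^p(X,\mu;\C^E\otimes H).$$
The self-adjoint operator
$$D_i=\begin{pmatrix}0&\delta_i^*\\ \delta_i&0\end{pmatrix}$$
acts in the variable $x_i$ and in the $i$-th factor of $\C^E=(\C^2)^{\otimes d}$. These operators commute strongly. If $a:=\sum a_i$ is zero, we put $D=(D_1,\dots,D_d)$ and $n=d$. Otherwise we put $D=(\sqrt a\,I,D_1,\dots,D_d)$ and $n=d+1$. In both cases
$$A:=|D|^2=a+\sum_{i=1}^dD_i^2=\bigoplus_{\varepsilon\in E}A_\varepsilon,\qquad A_\varepsilon=\sum_{\varepsilon_i=0}L_i+\sum_{\varepsilon_i=1}M_i.$$
In particular $A_{(0,\dots,0)}=L:=\sum L_i$.

Let $m$ be a bounded continuous function on $\R^n\setminus\{0\}$ with values in the linear maps $H_1\to H_2$, and set $m(0)=0$. The joint spectral theorem defines $m(D)\colon\LL^2(H_1)\to\LL^2(H_2)$, with norm at most $\sup|m|$. We denote by $\|m(D)\|_{p\to p}$ its $\LL^p$ norm on $\LL^2\cap\LL^p$.

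The Euclidean case is $X_i=\R$, $w_i=1$, $q_i=0$, $a_i=0$. Then $D_i$ equals $-i\partial_{x_i}$ times the constant matrix $\left(\begin{smallmatrix}0&-i\\ i&0\end{smallmatrix}\right)$. On the common $+1$ eigenspace of these matrices, $m(D)$ is the Fourier multiplier $m(-i\nabla)$.

We now list the known facts that we use.

\emph{Domination and finite propagation.} By local parabolic regularity, the above semigroups have continuous real symmetric kernels. If $p_t(x,y)$ is the kernel of $P_t$, then by \eqref{H2} the kernel of $e^{-tA_\varepsilon}$ is $k_t^\varepsilon(x,y)p_t(x,y)$ with $|k_t^\varepsilon|\le1$. Hence
\begin{equation}\label{eq:dom}
|e^{-tA}f|^2\le(P_t|f|)^2\le P_t(|f|^2),\qquad f\in\LL^2(H).
\end{equation}
Let $f_1,f_2$ be supported in open sets at distance $\rho$. The Davies--Gaffney estimate for $P_t$ and \eqref{eq:dom} give $|\sk{e^{-tA}f_1}{f_2}|\le e^{-\rho^2/4t}\|f_1\|_2\|f_2\|_2$. By \cite[Theorem 2]{Si}, applied to each $A_\varepsilon$, this implies
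\begin{equation}\label{eq:fps}
\sk{\cos(s\sqrt A)f_1}{f_2}=0,\qquad|s|<\rho.
\end{equation}

\emph{Harnack inequality.} For $\alpha>1$, bounded $g\ge0$ and $x,y\in X$,
\begin{equation}\label{eq:har}
P_tg(x)\le\big(P_t(g^\alpha)(y)\big)^{1/\alpha}\exp\Big(\frac{|x-y|^2}{4(\alpha-1)t}\Big).
\end{equation}
This is Wang's inequality \cite{Wa1,Wa2} for the Neumann semigroup of a log-concave weight on a compact interval. It passes to $X_i$ by exhaustion, since the Neumann forms of the subintervals increase to that of $X_i$. It passes to $X$ by applying it in one variable at a time. This is our only use of \eqref{H1}.

\emph{Maximal theorem} \cite{St2}. For $1<s<\infty$ we have $\|\sup_{t>0}P_t|g|\|_s\le C_s\|g\|_s$.

\emph{Cowling's theorem} \cite{Co}. Let $\mathcal B\ge0$ be self-adjoint on some $L^2$ space, with $e^{-t\mathcal B}$ contractive on every $L^s$, $1\le s\le\infty$. If $\pi\gamma/2<\nu<\pi/2$ and $h$ is bounded and holomorphic on $\Sigma_\nu$, with $h(0)=0$, then
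\begin{equation}\label{eq:cow}
\|h(\mathcal B)\|_{p\to p}\le C(p,\nu)\sup_{\Sigma_\nu}|h|.
\end{equation}
The constant does not depend on $\mathcal B$, as one sees by taking direct sums.

\section{General results for multipliers}\label{sec:gen}

Assumptions \eqref{H1} and \eqref{H2} are in force, and $V_\theta$ now denotes the cone in $\C^n$. Note that
\begin{equation}\label{eq:kappa}
V_\theta=\{\zeta\in\C^n\colon|\zeta|^2<\kappa\Re(\zeta\cdot\zeta)\},\qquad\kappa=\frac{1+\theta^2}{1-\theta^2}.
\end{equation}
Our main result is the following.

\begin{thm}\label{thm:main}
Let $1<p<\infty$ and $0<\theta<1$. Assume that
$$\text{\rm(a)}\quad\gamma\le e^{-6/\theta}\qquad\text{or}\qquad\text{\rm(b)}\quad1-\theta^2\le\frac1{4p^*}.$$
Then every bounded holomorphic matrix-valued function $m$ on $V_\theta$ satisfies
\begin{equation}\label{eq:main}
\|m(D)\|_{p\to p}\le C(p,\theta)\sup_{V_\theta}|m|.
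\end{equation}
\end{thm}

\begin{cor}\label{cor:mik}
Let $m$ be smooth on $\R^n\setminus\{0\}$ and satisfy \eqref{eq:mik} with $B\ge1$. If $\gamma\le e^{-12B}$, then $\|m(D)\|_{p\to p}\le C(p,B)$.
\end{cor}

Both conditions in Theorem \ref{thm:main} are of the right order. This is the content of the next theorem, which is proved in Section \ref{sec:sharp}.

\begin{thm}\label{thm:sharp}
Consider the Euclidean case.
\begin{enumerate}[\rm(i)]
\item Suppose $\gamma\ge100\,e^{-1/(600\theta)}$. For each $d\ge2$ there is a scalar holomorphic function $m$ on $V_\theta$, real on $\R^d\setminus\{0\}$ and homogeneous of degree zero, such that
$$\sup_{V_\theta}|m|\le1\qquad\text{and}\qquad\|m(-i\nabla)\|_{p\to p}\ge\tfrac18e^{\gamma d/100}.$$
\item If $1-\theta^2>2/p^*$, then \eqref{eq:main} does not hold with a constant independent of $d$, $H_1$ and $H_2$.
\end{enumerate}
\end{thm}

\begin{remark}
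Suppose $|m|\le1$ on $V_\theta$. Cauchy's estimate for $m(\xi+\sum_{j=1}^kz_je_j)$ on the polydisc $|z_j|\le\theta|\xi|/(2k)$ gives \eqref{eq:mik} with $B=6/\theta$, because $(2k)^k\le6^kk!$. So (i) yields the negative statement in the introduction. Also, let $(N_k)$ be any positive sequence with $(N_k/k!)^{1/k}\to\infty$. Then $\sup_kB^kk!/N_k<\infty$ for every $B$. Hence replacing $B^kk!$ by $N_k$ in \eqref{eq:mik} gives a dimension-free bound for no $p\ne2$.
\end{remark}

The analytic ingredient in the proof of Theorem \ref{thm:main} is an estimate for polynomial symbols with radial coefficients. We state it here and prove it in Section \ref{sec:poly}.

\begin{prop}\label{pro:poly}
Let $1<p<\infty$, $\pi\gamma/2<\varphi<\pi/2$ and $k\in\N$. Let $Q(\xi;z)$ be a homogeneous polynomial of degree $k$ in $\xi$, whose matrix coefficients are holomorphic in $z$ near $\overline{\Sigma_\varphi}\setminus\{0\}$. Assume that
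\begin{equation}\label{eq:Qb}
|Q(\xi;z)|\le|\xi|^k(\Re z)^{-k/2},\qquad\xi\in\R^n,\quad z\in\overline{\Sigma_\varphi}\setminus\{0\}.
\end{equation}
Then the multiplier $Q(D;A)$ with symbol $Q(\xi;|\xi|^2)$ satisfies
$$\|Q(D;A)\|_{p\to p}\le C(p,\varphi)(k+1)^3\beta^k$$
with $\beta=\sqrt{p^*+2}$. If $p^*\le4$, this also holds with $\beta=6^\gamma$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume $|m|\le1$ on $V_\theta$. Write $\zeta=(s,\zeta')\in\C\times\C^{n-1}$ and $z=\zeta\cdot\zeta=s^2+\zeta'\cdot\zeta'$. The cone is invariant under $s\mapsto-s$, and an even holomorphic function of $s$ is a holomorphic function of $s^2$. Splitting $m$ into its even and odd parts in $s$, we therefore get
\begin{equation}\label{eq:split}
m(s,\zeta')=m^+(z,\zeta')+s\,m^-(z,\zeta').
\end{equation}
By \eqref{eq:kappa}, the functions $m^\pm$ are holomorphic on
$$\mathcal O=\{(z,\zeta')\colon|\zeta'|^2+|z-\zeta'\cdot\zeta'|<\kappa\Re z\},$$
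and there
\begin{equation}\label{eq:pm}
|m^+|\le1,\qquad|z-\zeta'\cdot\zeta'|^{1/2}\,|m^-|\le1.
\end{equation}
Let $m_j^\pm(z,\zeta')$ be the homogeneous term of degree $j$ in the Taylor series of $m^\pm(z,\cdot)$ at $0$. Its coefficients are holomorphic in the sector $|z|<\kappa\Re z$. Below, $e$ is any real unit vector in $\R^{n-1}$. If $n=1$, there is no variable $\zeta'$, and the bounds for $m^\pm$ that we need are already contained in \eqref{eq:pm}.

{\bf Case (b).} Here $\kappa\ge8p^*-1>7p^*$. Define $\varphi$ by $\cos\varphi=1/p^*$. Since $\cos(\pi\gamma/2)=\sin(\pi/p^*)\ge2/p^*$, we have $\varphi>\pi\gamma/2$.

Let $z\in\overline{\Sigma_\varphi}\setminus\{0\}$ and $x=\Re z$, so that $|z|\le p^*x$. Put $R=\sqrt{3p^*}$. If $w\in\C$ and $|w|^2\le R^2x$, then $|w|^2+|z-w^2|\le7p^*x$, so $(z,we)\in\mathcal O$. On the circle $|w|^2=R^2x$ we have $|z-w^2|\ge x$. Cauchy's estimates and \eqref{eq:pm} give, for real $\xi'$,
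$$|m_j^+(z,\xi')|\le|\xi'|^jR^{-j}x^{-j/2},\qquad|m_j^-(z,\xi')|\le|\xi'|^jR^{-j}x^{-(j+1)/2}.$$
For $\xi=(s,\xi')$ set $Q_k(\xi;z)=m_k^+(z,\xi')+s\,m_{k-1}^-(z,\xi')$, with $m_{-1}^-=0$. Then $Q_k$ satisfies \eqref{eq:Qb} up to the factor $(1+R)R^{-k}$. By \eqref{eq:split},
$$m(\xi)=\sum_{k\ge0}Q_k(\xi;|\xi|^2)$$
uniformly on $\R^n\setminus\{0\}$. As $(p^*+2)/R^2\le2/3$, the bounds from Proposition \ref{pro:poly} are summable, and \eqref{eq:main} follows.

{\bf Case (a).} Now $p^*\le4$. Take $\varphi=\theta$, which exceeds $\pi\gamma/2$ because $\gamma<\theta/6$. Consider the ellipse
$$\mathcal E=\{\sin t\colon|\Im t|<\theta/2\}.$$
It is convex and contains $[-1,1]$. Since $|\sin t|^2+|\cos t|^2=\cosh(2\Im t)$, we have $|w|^2+|1-w^2|\le\cosh\theta$ on $\overline{\mathcal E}$. Moreover,
$$\cosh\theta\le1+\theta^2<\kappa(1-\theta^2/2)\le\kappa\cos\theta.$$
Hence $(z,\sqrt z\,we)\in\mathcal O$ for $w\in\overline{\mathcal E}$ and $z\in\overline{\Sigma_\theta}\setminus\{0\}$. On $\partial\mathcal E$ we have $|1-w^2|^{1/2}\ge\sinh(\theta/2)\ge\theta/2$. By \eqref{eq:pm} and the maximum principle, $|\sqrt z\,m^-(z,\sqrt z\,we)|\le2/\theta$ on $\overline{\mathcal E}$.

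For a real unit vector $\omega=(\omega_1,\omega')$ define
$$F(w)=m^+(z,\sqrt z\,w\omega')+\omega_1\sqrt z\,m^-(z,\sqrt z\,w\omega'),\qquad w\in\mathcal E.$$
Since $|\omega'|\mathcal E\subseteq\mathcal E$, this function is holomorphic and $|F|\le3/\theta$. Also $F(1)=m(\sqrt z\,\omega)$. The $j$-th Taylor coefficient of $F$ at $0$ is
$$z^{j/2}\big(m_j^+(z,\omega')+\omega_1\sqrt z\,m_j^-(z,\omega')\big),$$
a polynomial in $\omega$ of degree at most $j+1$.

The point $1$ need not lie in the disc of convergence of $F$, so we change the variable. The function
$$\chi(v)=\sin\Big(-\frac\theta\pi\log(1-v)\Big)$$
maps the unit disc into $\mathcal E$. It satisfies $\chi(0)=0$ and $\chi(v_0)=1$, where $v_0=1-e^{-\pi^2/(2\theta)}$. Write $F(\chi(v))=\sum_kG_k(\omega;z)v^k$. Each $G_k$ is a fixed linear combination of the Taylor coefficients of $F$ of order at most $k$. So it is a polynomial in $\omega$ of degree at most $k+1$, with coefficients holomorphic in $z$. By Cauchy's estimate,
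$$|G_k(\omega;z)|\le3/\theta\quad\text{for }|\omega|=1,\qquad m(\sqrt z\,\omega)=\sum_{k\ge0}v_0^k\,G_k(\omega;z).$$

The even and odd parts of $G_k$ in $\omega$ obey the same bound. Multiplying their terms by powers of $|\omega|^2$, we turn them into homogeneous polynomials $G_{k,l}$ of degrees $l\in\{k,k+1\}$, without changing them on the unit sphere. Then $Q_{k,l}(\xi;z)=z^{-l/2}G_{k,l}(\xi;z)$ satisfies \eqref{eq:Qb} up to the factor $3/\theta$, and
$$m(\xi)=\sum_{k\ge0}v_0^k\big(Q_{k,k}(\xi;|\xi|^2)+Q_{k,k+1}(\xi;|\xi|^2)\big)$$
uniformly on $\R^n\setminus\{0\}$. Proposition \ref{pro:poly} gives
$$\|m(D)\|_{p\to p}\le C(p,\theta)\sum_{k\ge0}(k+2)^3(6^\gamma v_0)^k.$$
Finally, $\gamma\log6\le e^{-6/\theta}\log6<e^{-5/\theta}<e^{-\pi^2/(2\theta)}\le-\log v_0$. Thus $6^\gamma v_0<1$ and the series converges.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mik}]
Let $\theta=1/(2B)$. By \eqref{eq:mik}, the smooth functions
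$$T_N(\xi+i\eta)=\sum_{k=0}^N\frac{(i\eta\cdot\nabla)^km(\xi)}{k!}$$
converge uniformly on $V_\theta$ to an extension of $m$ bounded by $2$. We have
$$(\partial_{\xi_j}+i\partial_{\eta_j})T_N=\frac{(i\eta\cdot\nabla)^N\partial_jm(\xi)}{N!},$$
whose norm is at most $(N+1)2^{-N}B/|\xi|$. So the limit is holomorphic, and Theorem \ref{thm:main}(a) applies.
\end{proof}

\section{Polynomial symbols}\label{sec:poly}

In this section we prove Proposition \ref{pro:poly}.

\subsection{A weighted estimate at one scale}

\begin{lema}\label{lem:w}
Let $p>2$, $\alpha=1+2/p$ and $t>0$. Let $Q$ be a matrix-valued homogeneous polynomial of degree $k$ with $|Q(\xi)|\le|\xi|^k$ on $\R^n$, and put $S=t^{k/2}Q(D)e^{-tA}$. Then for $f\in\LL^2(H_1)$ and bounded, compactly supported $g\ge0$,
$$\int_X|Sf|^2g\,d\mu\le4\,\Gamma(\tfrac k2+1)^2(p+2)^k\int_X|f|^2\sup_{s>0}\big(P_s(g^\alpha)\big)^{1/\alpha}d\mu.$$
\end{lema}

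\begin{proof}
For $\rho>0$ let $U_\rho$ be the multiplier with symbol $Q(\xi)|\xi|^{-k}J_k(\rho|\xi|)$, extended continuously to $\xi=0$. Here $J_k$ is the Bessel function. Since $|J_k|\le1$, the operator $U_\rho$ is a contraction on $\LL^2$.

We claim that $\sk{U_\rho f_1}{f_2}=0$ if $f_1,f_2$ are supported in open sets $O_1,O_2$ at distance greater than $\rho$. By Poisson's integral \cite[\S3.3]{Wat},
$$G(r):=r^{-k}J_k(\rho r)=c_k\rho^k\int_{-1}^1\cos(\rho ru)(1-u^2)^{k-1/2}du.$$
So \eqref{eq:fps} shows that $G(\sqrt A)f_1$ vanishes on $O_2$. This function belongs to $\Dom(A^{k/2})$, and on that domain $Q(D)$ acts as a differential operator. Hence $U_\rho f_1=Q(D)G(\sqrt A)f_1$ vanishes on $O_2$, as claimed.

Put $\epsilon=2/(p+4)$, $\tau=\epsilon t$ and $s=(1-\epsilon)t$. Define the bounded continuous weights
$$W_1=P_sg,\qquad W_2=\big(P_s(g^\alpha)\big)^{1/\alpha}.$$
By \eqref{eq:har}, $W_1(x)\le W_2(y)\exp(p|x-y|^2/(8s))$. Set $K=\exp(p\rho^2/(8s))$. For $\lambda>0$ let $O=\{W_1>\lambda\}$. By the claim, the values of $U_\rho f$ on $O$ depend only on the restriction of $f$ to $\{y\colon\dist(y,O)\le\rho\}$. On this set $KW_2\ge\lambda$. Therefore
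$$\int_{\{W_1>\lambda\}}|U_\rho f|^2d\mu\le\int_{\{KW_2\ge\lambda\}}|f|^2d\mu.$$
Integrating in $\lambda$, we obtain
\begin{equation}\label{eq:two}
\|U_\rho f\|_{L^2(W_1d\mu)}\le e^{p\rho^2/(16s)}\|f\|_{L^2(W_2d\mu)}.
\end{equation}

Weber's integral \cite[\S13.3]{Wat} reads
$$r^ke^{-\tau r^2}=(2\tau)^{-k-1}\int_0^\infty J_k(\rho r)\,\rho^{k+1}e^{-\rho^2/(4\tau)}d\rho.$$
It follows that $Sf=e^{-sA}F$, where
$$F=t^{k/2}(2\tau)^{-k-1}\int_0^\infty U_\rho f\,\rho^{k+1}e^{-\rho^2/(4\tau)}d\rho.$$
By \eqref{eq:dom} and the symmetry of $P_s$, we have $\|Sf\|_{L^2(g\,d\mu)}\le\|F\|_{L^2(W_1d\mu)}$. Our choice of $\epsilon$ gives
$$\frac1{4\tau}-\frac p{16s}=\frac1{4t\epsilon^2(p+2)}.$$
By \eqref{eq:two} and Minkowski's inequality, $\|F\|_{L^2(W_1d\mu)}$ is at most $\|f\|_{L^2(W_2d\mu)}$ times
$$t^{k/2}(2\tau)^{-k-1}\int_0^\infty\rho^{k+1}\exp\Big(-\frac{\rho^2}{4t\epsilon^2(p+2)}\Big)d\rho=\epsilon\,\Gamma(\tfrac k2+1)(p+2)^{k/2+1}.$$
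Since $\epsilon(p+2)\le2$, the lemma follows.
\end{proof}

\subsection{Square function estimates}

\begin{lema}\label{lem:R}
Let $1<p<\infty$. Let $S_j=t_j^{k/2}Q_j(D)e^{-t_jA}$, where $t_j>0$ and each $Q_j$ is a polynomial as in Lemma \ref{lem:w}. With $\beta$ as in Proposition \ref{pro:poly},
$$\Big\|\Big(\sum_j|S_jf_j|^2\Big)^{1/2}\Big\|_p\le C_p\,\Gamma(\tfrac k2+1)\,\beta^k\,\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_p.$$
\end{lema}

\begin{proof}
The adjoints $S_j^*$ have the same form, so we may assume $p\ge2$. For $p=2$ the norm is at most $\sup_{u>0}u^{k/2}e^{-u}\le\Gamma(k/2+1)$.

For $p>2$ let $r=p/(p-2)$ be the exponent dual to $p/2$. Since $r>\alpha=1+2/p$, the maximal theorem on $L^{r/\alpha}$ gives $\|\sup_s(P_s(g^\alpha))^{1/\alpha}\|_r\le C_p\|g\|_r$. Sum the inequality of Lemma \ref{lem:w} over $j$, apply H\"older's inequality, and take the supremum over $\|g\|_r\le1$. This proves the estimate with $\beta=\sqrt{p+2}$.

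For $2\le p\le4$ we interpolate between the exponents $2$ and $4$. The interpolation parameter is $2\gamma$, which gives $\beta=(\sqrt6)^{2\gamma}=6^\gamma$.
\end{proof}

The next lemma is standard for a single semigroup. We need it for $A=\bigoplus A_\varepsilon$, uniformly in the number of components.

\begin{lema}\label{lem:LP}
Let $1<p<\infty$ and $\pi\gamma/2<\nu<\pi/2$. Let $\Psi_j$ be holomorphic on $\Sigma_\nu$, with $\Psi_j(0)=\Psi_j(0^+)=0$ and $\sum_j|\Psi_j|\le1$. Then
$$\Big\|\Big(\sum_j|\Psi_j(A)f|^2\Big)^{1/2}\Big\|_p\le C(p,\nu)\|f\|_p,\qquad f\in\LL^2(H)\cap\LL^p(H).$$
\end{lema}

\begin{proof}
By the Khintchine--Kahane inequality it suffices to bound $h(A)$ for finite sums $h=\sum\pm\Psi_j$. Give $\Omega=\{-1,1\}^E$ its uniform probability measure. Let $T_t$ be the operator on $X\times\Omega$ with kernel
$$p_t(x,y)\prod_{\varepsilon\in E}\big(1+k_t^\varepsilon(x,y)\,\sigma_\varepsilon\sigma_\varepsilon'\big),\qquad\sigma,\sigma'\in\Omega.$$
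This kernel is symmetric and non-negative, and $T_t1\le1$. So \eqref{eq:cow} applies to $\mathcal B_t=(I-T_t)/t$. The bound \eqref{eq:cow} extends to $H$-valued functions by the Marcinkiewicz--Zygmund theorem.

For $f=(f_\varepsilon)\in\LL^p(H)$ put $\iota f(x,\sigma)=\sum_\varepsilon\sigma_\varepsilon f_\varepsilon(x)$. By the Khintchine--Kahane inequality, $\|\iota f\|_p$ is comparable to $\|f\|_p$, with constants depending only on $p$. Moreover $T_t\iota=\iota e^{-tA}$, and so $h(\mathcal B_t)\iota=\iota\,h\big((I-e^{-tA})/t\big)$. Thus
$$\big\|h\big((I-e^{-tA})/t\big)f\big\|_p\le C(p,\nu)\|f\|_p.$$
The function $h$ is bounded and continuous on $[0,\infty)$. Hence the function on the left converges to $h(A)f$ in $\LL^2$ as $t\to0$, and Fatou's lemma completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{pro:poly}}

Fix $\nu=(\varphi+\pi\gamma/2)/2$ and write $\lambda=|\xi|^2$.

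{\bf Step 1: integrals over scales.} Let $Q_t$, $t>0$, be a continuous family of polynomials as in Lemma \ref{lem:w}. Let $h$ be bounded and holomorphic on $\Sigma_\nu$. We show that the symbol
$$M(\xi)=\int_0^\infty(t\lambda)^2e^{-t\lambda}h(t\lambda)\,t^{k/2}Q_t(\xi)\,\frac{dt}t$$
satisfies
\begin{equation}\label{eq:step1}
\|M(D)\|_{p\to p}\le C(p,\nu)(k+2)^2\,\Gamma(\tfrac k2+1)\,\beta^k\sup_{\Sigma_\nu}|h|.
\end{equation}
The integral converges absolutely, with a bound uniform in $\xi$. Put $\psi(z)=ze^{-z}$ and $\epsilon=1/(2k+4)$, and let
$$S_t=\big((1-2\epsilon)t\big)^{k/2}Q_t(D)e^{-(1-2\epsilon)tA}.$$
Write $t=t_j=2^js$, with $j\in\Z$ and $1\le s<2$. The spectral theorem gives
\begin{multline*}
\sk{M(D)f}g=\epsilon^{-2}(1-2\epsilon)^{-k/2}\\
\times\int_1^2\sum_{j\in\Z}\sk{S_{t_j}\psi(\epsilon t_jA)h(t_jA)f}{\psi(\epsilon t_jA)g}\,\frac{ds}s.
\end{multline*}
We have $(1-2\epsilon)^{-k/2}\le e^{1/2}$, and $\sum_j|\psi(\epsilon t_jz)|\le C_\nu$ on $\Sigma_\nu$. For fixed $s$ we apply the Cauchy--Schwarz and H\"older inequalities, then Lemma \ref{lem:R}, and then Lemma \ref{lem:LP} for $p$ and for its dual exponent. This gives \eqref{eq:step1}.

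{\bf Step 2: a reproducing formula.} Fix $\xi\ne0$ and put $N=k/2+1$. For $z$ in the closed sector let $x=\Re z$ and $t=N/x$, and define
$$G(z)=Q(\xi;z)\,(\lambda/z)^2e^{t(z-\lambda)}.$$
Then $G(\lambda)=Q(\xi;\lambda)$. Only the dependence of $t$ on $z$ is not holomorphic, so
$$\partial_{\bar z}G=-\frac N{2x^2}(z-\lambda)G.$$
By \eqref{eq:Qb}, $|G(z)|\le C_{\xi,k}\,x^{-k/2-2}e^{-N\lambda/x}$. This decays as $x\to0$ and as $x\to\infty$. Applying the Cauchy--Pompeiu formula on truncated sectors and passing to the limit, we get
$$Q(\xi;\lambda)=\frac1{2\pi i}\int_{\partial\Sigma_\varphi}\frac{G(z)}{z-\lambda}\,dz+\frac N{2\pi}\iint_{\Sigma_\varphi}\frac{G(z)}{x^2}\,dx\,d(\Im z).$$

Now write $z=Nu/t$, with $u=1+iy$ and $|y|\le Y:=\tan\varphi$. Put
$$I_{u,h}(\xi)=\int_0^\infty(t\lambda)^2e^{-t\lambda}h(t\lambda)\,e^{Nu}Q(\xi;Nu/t)\,\frac{dt}t,$$
and let $u_\pm=1\pm iY$ and $h_\pm(z)=(1-z/(Nu_\pm))^{-1}$. The formula becomes
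\begin{equation}\label{eq:rep}
Q(\xi;\lambda)=\frac1{2\pi iN^2}\Big(\frac{I_{u_-,h_-}(\xi)}{u_-^2}-\frac{I_{u_+,h_+}(\xi)}{u_+^2}\Big)+\frac1{2\pi N}\int_{-Y}^Y\frac{I_{1+iy,1}(\xi)}{(1+iy)^2}\,dy.
\end{equation}
On $\Sigma_\nu$ we have $|h_\pm|\le1/\sin(\varphi-\nu)$. By \eqref{eq:Qb},
$$|e^{Nu}Q(\xi;Nu/t)|\le e^NN^{-k/2}\,t^{k/2}|\xi|^k.$$
So \eqref{eq:step1} applies to each symbol $I_{u,h}$ in \eqref{eq:rep}, with the extra factor $e^NN^{-k/2}$. Stirling's formula gives $e^NN^{-k/2}\Gamma(k/2+1)\le C\sqrt N$. The coefficients in \eqref{eq:rep} have total mass at most $1$, and the proposition follows. \qed

\section{Sharpness}\label{sec:sharp}

We now prove Theorem \ref{thm:sharp}. Passing to adjoints, we may assume $p<2$, so that $\gamma=2/p-1$. This is allowed because the adjoint of a multiplier has the symbol $m(\xi)^*$, whose holomorphic extension $m(\bar\zeta)^*$ has the same supremum on $V_\theta$.

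\subsection{Narrow cones: proof of (i)}

Since $\gamma<1$, the hypothesis forces $\theta<1/600$. We shall show that an analytic symbol can take arbitrary signs, with only slightly damped amplitude, on an exponentially large set of lattice points.

{\bf The frequencies.} Let $\mathcal C$ be a subgroup of $\{-1,1\}^d$ that is maximal subject to the condition that distinct elements differ in at least $d/50$ coordinates. By maximality, every point of the cube differs from some element of $\mathcal C$ in fewer than $d/50$ coordinates. The binary entropy of $1/50$ is less than $0.15$. This gives the Gilbert--Varshamov bound $|\mathcal C|\ge2^{0.85d}$. For distinct $y,y'\in\mathcal C$ we have
\begin{equation}\label{eq:sep}
y\cdot y'\le0.96\,d.
\end{equation}

On the torus, with normalized measure, let $f(x)=\sum_{y\in\mathcal C}e^{iy\cdot x}$. The indicator of $\mathcal C$ is an average of characters $y\mapsto\prod_{j\in T}y_j$. Hence $f$ is an average of the functions $\prod_{j\in T}(2i\sin x_j)\prod_{j\notin T}(2\cos x_j)$, and $\|f\|_1\le(4/\pi)^d$. Also $\|f\|_2=|\mathcal C|^{1/2}$. Since $2^{0.425}\pi/4>e^{1/20}$, H\"older's inequality gives
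\begin{equation}\label{eq:fsmall}
\|f\|_p\le\|f\|_1^\gamma\|f\|_2^{1-\gamma}\le e^{-\gamma d/20}|\mathcal C|^{1/2}.
\end{equation}
On the other hand, by Khintchine's inequality there are signs $\sigma_y$ such that
\begin{equation}\label{eq:fbig}
\Big\|\sum_{y\in\mathcal C}\sigma_ye^{iy\cdot x}\Big\|_p\ge\tfrac12|\mathcal C|^{1/2}.
\end{equation}

{\bf The symbol.} Put
$$b(t)=\exp\Big(-4d\exp\frac{0.995-t}{3\theta}\Big).$$
Since $\cos1>1/2$, in the strip $|\Im t|\le3\theta$ we have
\begin{equation}\label{eq:b}
|b(t)|\le1,\qquad\text{and}\qquad|b(t)|\le e^{-2d}\ \text{ if }\Re t\le0.995.
\end{equation}
By the hypothesis on $\gamma$,
\begin{equation}\label{eq:b1}
b(1)=\exp\big(-4d\,e^{-1/(600\theta)}\big)\ge e^{-\gamma d/25}.
\end{equation}
Define
$$m(\zeta)=\frac12\sum_{y\in\mathcal C}\sigma_y\,b\Big(\frac{\zeta\cdot y}{\sqrt d\,\sqrt{\zeta\cdot\zeta}}\Big),\qquad\zeta\in V_\theta.$$
This function is holomorphic, homogeneous of degree zero, and real for real $\zeta$.

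To bound it, let $\zeta=\xi+i\eta\in V_\theta$ with $|\xi|=1$. Then $|\zeta\cdot\zeta-1|\le3\theta$, which gives $|\zeta/\sqrt{\zeta\cdot\zeta}-\xi|\le3\theta\le0.005$. So the argument of $b$ lies within $3\theta$ of the real number $\xi\cdot y/\sqrt d$. By \eqref{eq:sep}, the unit vectors $y/\sqrt d$ are at mutual distance at least $\sqrt{0.08}$. The inequality $\xi\cdot y/\sqrt d>0.99$ means that $|\xi-y/\sqrt d|<\sqrt{0.02}$, so it holds for at most one $y\in\mathcal C$. Now \eqref{eq:b} gives
$$|m(\zeta)|\le\tfrac12(1+2^de^{-2d})\le1.$$

{\bf The lower bound.} By \eqref{eq:sep} and \eqref{eq:b}, for $y\in\mathcal C$ we have $|2m(y)-\sigma_yb(1)|\le2^de^{-2d}\le e^{-d}$. We estimate the resulting error in $L^2$. Using \eqref{eq:fbig} and \eqref{eq:b1}, we get for $d\ge2$
$$\Big\|\sum_{y\in\mathcal C}m(y)e^{iy\cdot x}\Big\|_p\ge\tfrac12\big(\tfrac12b(1)-e^{-d}\big)|\mathcal C|^{1/2}\ge\tfrac18e^{-\gamma d/25}|\mathcal C|^{1/2}.$$
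By de Leeuw's restriction theorem, the left side is at most $\|m(-i\nabla)\|_{p\to p}\|f\|_p$. (The proof in \cite[Chapter VII, Theorem 3.8]{SW} uses continuity of $m$ only at the frequencies of $f$.) Comparison with \eqref{eq:fsmall} proves (i). \qed

\subsection{Wide cones: proof of (ii)}

Let $m_k(\zeta)=\zeta^{\otimes2k}/(\zeta\cdot\zeta)^k$. By \eqref{eq:kappa}, $|m_k|\le\kappa^k$ on $V_\theta$. If \eqref{eq:main} holds with a dimension-free constant $C$, then $u=e^{-|x|^2/2}$ satisfies
\begin{equation}\label{eq:test}
\|\nabla^{2k}u\|_p\le C\kappa^k\|\Delta^ku\|_p
\end{equation}
for all $k$ and $d$.

Put $s=|x|^2$. We have
$$\Delta(h(s)u)=\big((s-d)h+(2d-4s)h'+4sh''\big)u.$$
By induction, $\Delta^ku/u$ equals $(s-d)^k$ plus a polynomial in $(s,d)$ of total degree less than $k$. Differentiating $2k$ times in the direction $x/|x|$ gives $|\nabla^{2k}u|\ge|\mathrm{He}_{2k}(|x|)|\,u$, where $\mathrm{He}_{2k}$ is the monic Hermite polynomial.

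Under the probability measure proportional to $u^p\,dx$, the variable $s/d$ tends to $1/p$ in all moments as $d\to\infty$. Divide \eqref{eq:test} by $d^k\|u\|_p$ and let $d\to\infty$. We obtain $p^{-k}\le C\kappa^k(1-1/p)^k$. Letting $k\to\infty$ gives $\kappa\ge1/(p-1)=p^*-1$, which is equivalent to $1-\theta^2\le2/p^*$. \qed

\section{Examples}\label{sec:ex}

We first check \eqref{H1} and \eqref{H2} for the classical expansions, and then give two applications. We refer to \cite[Section 7]{NS2} for the eigenfunctions. Different coordinates may carry different expansions, so we drop the index $i$.

We use a standard domination fact \cite[Chapters 2 and 4]{Ou}. Let $V\ge0$. The Friedrichs extension of $\tilde L+V$ from $C_c^\infty$, and the form sum of the Neumann operator $\tilde L$ and $V$, both generate semigroups dominated by $e^{-t\tilde L}$. Since $C_c^\infty$ is a core for $\delta^*$, the operator $M$ is always the Friedrichs extension of $\tilde L+r+v$. So the part of \eqref{H2} concerning $M$ holds whenever $r+v\ge0$.

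\subsection{Hermite, Laguerre and Jacobi polynomial expansions}

If $q=0$, then $L=\tilde L+a$ and $v=-(\log w)''$. Hence $v\ge0$ implies both \eqref{H1} and \eqref{H2}. In the arclength variable, the three classical weights are
\begin{gather*}
e^{-x^2}\ \text{ on }\R,\qquad x^{2\alpha+1}e^{-x^2/4}\ \text{ on }(0,\infty),\\
\big(\sin\tfrac x2\big)^{2\alpha+1}\big(\cos\tfrac x2\big)^{2\beta+1}\ \text{ on }(0,\pi).
\end{gather*}
They are log-concave for $\alpha,\beta\ge-1/2$. The Neumann operators are diagonalized by the classical polynomials in $x$, $x^2/4$ and $\cos x$, respectively.

\subsection{Hermite, Laguerre and Jacobi function expansions}

Here $q=-\phi'/\phi$, where $\phi$ is the ground state, and $a$ is the lowest eigenvalue. Multiplication by $\phi$ identifies $L-a$ with the Neumann operator of the weight $\phi^2w$. Up to a dilation, this is one of the weights above. The data are as follows.
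\begin{enumerate}[(i)]
\item Hermite functions: $w=1$ on $\R$, and $r=x^2$.
\item Laguerre functions of Hermite type, $\alpha\ge1/2$: $w=1$ on $(0,\infty)$, and $r=x^2+(\alpha^2-1/4)x^{-2}$.
\item Jacobi functions, $\alpha,\beta\ge1/2$: $w=1$ on $(0,\pi)$, and
$$r=\frac{4\alpha^2-1}{16\sin^2(x/2)}+\frac{4\beta^2-1}{16\cos^2(x/2)}.$$
\item Laguerre functions of convolution type, $\alpha\ge-1/2$: $w=x^{2\alpha+1}$ on $(0,\infty)$, and $r=x^2$.
\end{enumerate}
In each case $w$ and $\phi$ are log-concave. So \eqref{H1} holds, $v\ge0$ by \eqref{eq:rv}, and $r\ge0$.

In cases (i)--(iii), the integral $\int dx/(\phi^2w)$ diverges at every finite endpoint. Therefore $C_c^\infty$ is a core for $\delta$, and $L$ is the Friedrichs extension of $\tilde L+r$. In case (iv) we have $q=x$ and $a=2\alpha+2$. Functions of bounded support form a core for $\delta$. For such functions, integration by parts gives
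$$\|\delta f\|_2^2+a\|f\|_2^2=\int(|f'|^2+x^2|f|^2)\,d\mu.$$
So $L$ is the form sum of $\tilde L$ and $x^2$. Thus \eqref{H2} holds in all four cases.

\subsection{Riesz transforms and joint spectral multipliers}

Assume \eqref{H1} and \eqref{H2}, and place a scalar function $f$ in the component $\varepsilon=(0,\dots,0)$. Then $D_if$ has the single non-zero component $\delta_if$. More generally, $D_{i_1}\cdots D_{i_k}f$ is obtained by applying $\delta_i$ and $\delta_i^*$ alternately in each variable, as in \cite{NS}. We set $L^{-k/2}=0$ on the kernel of $L$.

\begin{thm}\label{thm:app}
Let $1<p<\infty$.
\begin{enumerate}[\rm(i)]
\item For every $k\ge1$,
$$\Big\|\Big(\sum_{i_1,\dots,i_k=1}^d|D_{i_1}\cdots D_{i_k}L^{-k/2}f|^2\Big)^{1/2}\Big\|_p\le C_p(8p^*)^{k/2}\|f\|_p.$$
\item Let $M$ be bounded and holomorphic on
$$\Big\{z\in\C^d\colon\sum_{i=1}^d|z_i|<8p^*\Re\sum_{i=1}^dz_i\Big\},$$
and set $M(0)=0$. Then $\|M(L_1,\dots,L_d)f\|_p\le C_p\sup|M|\,\|f\|_p$.
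\end{enumerate}
\end{thm}

\begin{proof}
Use Theorem \ref{thm:main}(b) with $1-\theta^2=1/(4p^*)$, so that $\kappa<8p^*$. For (i), take $m(\zeta)=\zeta^{\otimes k}(\zeta\cdot\zeta)^{-k/2}$, which is bounded by $\kappa^{k/2}$ on $V_\theta$.

For (ii), let $\zeta_0$ be the coordinate corresponding to $\sqrt a\,I$, and put $z_i=\zeta_i^2+(a_i/a)\zeta_0^2$. If $a=0$, omit the last term. Then $\sum|z_i|\le|\zeta|^2$ and $\sum z_i=\zeta\cdot\zeta$. By \eqref{eq:kappa}, $m(\zeta)=M(z_1,\dots,z_d)$ is bounded and holomorphic on $V_\theta$. On the component $\varepsilon=(0,\dots,0)$ we have $m(D)=M(L_1,\dots,L_d)$.
\end{proof}

\begin{remark}
For $k=1$, part (i) is the dimension-free inequality of \cite{Wr2} for the expansions above, without its explicit dependence on $p$. The condition $\sum q_i^2\le K\sum r_i$ of that paper is not used, so the constant is uniform in the type parameters in all seven cases. In exchange we assume \eqref{H1}, which is an additional hypothesis when $q_i\ne0$.
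\end{remark}

\end{document}
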